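\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{defi}[lemm]{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title[Self-similar spectrum in magnetic fields]{Self-similarity of the spectrum of graphene and of Harper's model in magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
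We study an electron in a constant magnetic field on the hexagonal and on the square lattice, and prove that its spectrum is self-similar. For almost every flux, the recursion rules of Azbel and Hofstadter are realized by $C^1$ diffeomorphisms of the energy axis. For every quadratic irrational flux, the spectrum is a dynamically defined Cantor set. We also show that the geometry of Harper's spectrum is universal among analytic one-frequency Jacobi matrices which are critical, with acceleration one, throughout an energy interval.
\end{abstract}

\maketitle

\section{Introduction}

An electron hopping on a planar lattice in a constant magnetic field is described by Harper's operator if the lattice is square, and by the tight-binding model of graphene if it is hexagonal. Azbel \cite{Az} argued that the spectrum is organized by the continued fraction of the flux. Hofstadter \cite{Ho} found numerically that it splits into clusters, each of which looks like a distorted copy of the whole spectrum at another flux.

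For irrational flux, the spectrum is known to be a Cantor set of measure zero, both for Harper's operator \cite{La,AK} and for graphene \cite{BHJ}. But any two Cantor sets are homeomorphic, so these results do not say that the clusters resemble the whole. Our aim is to prove that they do, by showing that the distortion is a diffeomorphism.

We treat both lattices together. Let $\nu=1$ for the square lattice and $\nu=2$ for the hexagonal one, and let $2\pi\alpha$ be the flux through a cell, with $\alpha$ irrational. For $\nu=1$, let $\Sigma_\alpha$ be the spectrum of the critical almost Mathieu operator
\[
(Hu)_m=u_{m+1}+u_{m-1}+2\cos 2\pi(x+m\alpha)\,u_m .
\]
For $\nu=2$, let it be the spectrum of the operator denoted by $3Q_\Lambda(2\pi\alpha)$ in \cite{BHJ},
\begin{equation}\label{Q}
\begin{pmatrix}0&1+\tau_0+\tau_1\\(1+\tau_0+\tau_1)^*&0\end{pmatrix}\quad\text{on }\ell^2(\Z^2;\C^2),
\end{equation}
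where $(\tau_0u)_{j,k}=u_{j-1,k}$ and $(\tau_1u)_{j,k}=e^{-2\pi i\alpha j}u_{j,k-1}$.

Let $N_\alpha$ be the integrated density of states per unit cell, counted from the bottom of the spectrum if $\nu=1$ and from the Dirac point $E=0$ if $\nu=2$. Its range is $[1-\nu,1]$. Put
\[
\Gamma_\alpha=\Z+\alpha\Z,\qquad
\Gamma_\alpha^\circ=\Gamma_\alpha\ \ (\nu=1),\qquad
\Gamma_\alpha^\circ=\Gamma_\alpha\setminus2\Gamma_\alpha\ \ (\nu=2).
\]
We will see that the \emph{labels} of the gaps, that is, the values of $N_\alpha$ off $\Sigma_\alpha$, are exactly the points of $\Gamma^\circ_\alpha\cap[1-\nu,1]$. If $J$ is a closed interval between two labels, the \emph{cluster} $\Sigma_\alpha[J]$ is the part of the spectrum between the two gaps.

Let $a_k$ and $q_k$ be the partial quotients and the denominators of the continued fraction of $\alpha$, and let
\[
\cD=\{\alpha\in\R\setminus\Q:\ \log q_k=O(k),\ \log a_k=o(k)\}.
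\]
This set contains all numbers of bounded type, and it has full measure by L\'evy's theorem.

\begin{theo}\label{T1}
Let $\nu\in\{1,2\}$ and $\alpha\in\cD$, and let
\[
\alpha'=\frac{m_1\alpha+m_2}{m_3\alpha+m_4},\qquad \kappa=\frac{\pm1}{m_3\alpha+m_4},\qquad
\begin{pmatrix}m_1&m_2\\m_3&m_4\end{pmatrix}\in \mathrm{GL}_2(\Z).
\]
Let $\Sigma_\alpha[J]$ be a cluster, let $\lambda_0\in\nu\Gamma_{\alpha'}$, and assume that $J'=\kappa J+\lambda_0$ lies in $[1-\nu,1]$. Then there is a $C^1$ diffeomorphism $f$ of $\R$ such that
\[
f(\Sigma_\alpha[J])=\Sigma_{\alpha'}[J'],\qquad N_{\alpha'}\circ f=\kappa N_\alpha+\lambda_0\ \text{ on }\Sigma_\alpha[J].
\]
If $\alpha$ is of bounded type, $f$ can be taken in $C^{1+\gamma}$ for some $\gamma>0$.
\end{theo}

For example, take $0<\alpha<1$ and $\alpha'=\kappa=1/\alpha$. On the square lattice, every cluster with $J=[j\alpha,(j+1)\alpha]$ is a diffeomorphic copy of the whole of $\Sigma_{1/\alpha}$. This is Hofstadter's rule. In graphene, the same is true of the Landau levels $J=[(2j-1)\alpha,(2j+1)\alpha]$ around the Dirac point.

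When the continued fraction is eventually periodic, the spectrum is mapped to itself. Write $\tilde N_\alpha=(N_\alpha+\nu-1)/\nu\in[0,1]$.

\begin{theo}\label{T2}
Let $\nu\in\{1,2\}$ and let $\alpha$ be a quadratic irrational. Then $\Sigma_\alpha$ is a dynamically defined Cantor set. More precisely, there are $\beta>1$ and a mixing, expanding $C^{1+\gamma}$ Markov map $T:\Sigma_\alpha\to\Sigma_\alpha$ with $\tilde N_\alpha\circ T=\beta\tilde N_\alpha \pmod 1$. Moreover:
\begin{enumerate}
\item All clusters have the same Hausdorff and box dimension $\delta>0$, and their $\delta$-dimensional Hausdorff measure is positive and finite.
\item The density of states is comparable to the measure of maximal entropy of $T$. It is exact dimensional and obeys the multifractal formalism.
\item If $E\in\Sigma_\alpha$ and $N_\alpha(E)\in\Q(\alpha)$, there is $\sigma>1$ such that the sets $\sigma^k(\Sigma_\alpha-E)$ converge, in the Hausdorff metric of $\R\cup\{\infty\}$, to a Cantor set invariant under multiplication by $\sigma$.
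\end{enumerate}
\end{theo}

Part (3) covers all gap edges, the centre of Harper's spectrum, and the Dirac point. At the golden mean one can take $\beta=(1+\sqrt5)/2$ for $\nu=1$, and its cube for $\nu=2$.

Our last result is universality. Let $a>0$ and $v$ be real analytic on $\T=\R/\Z$, and consider
\begin{equation}\label{jacobi}
(Hu)_m=a(x+m\alpha)u_{m+1}+a(x+(m-1)\alpha)u_{m-1}+v(x+m\alpha)u_m,
\end{equation}
with spectrum $\Sigma$, integrated density of states $N$, and transfer matrix $A_E=a^{-1}\left(\begin{smallmatrix}v-E&-1\\a^2&0\end{smallmatrix}\right)$. Following Avila \cite{Av}, we say that $E$ is \emph{critical with acceleration one} if the Lyapunov exponent of $A_E(\cdot+i\epsilon)$ equals $2\pi|\epsilon|$ for all small $\epsilon$.

\begin{theo}\label{T3}
Let $\alpha\in\cD$, and suppose that all energies of $\Sigma$ in an open interval $I$ are critical with acceleration one. Then, with the exception of a discrete subset of $I$, every $E_0\in\Sigma\cap I$ has a neighbourhood $I_0$ and a $C^1$ diffeomorphism $f$ of $I_0$ onto an interval such that
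\[
f(\Sigma\cap I_0)=\Sigma_\alpha\cap f(I_0),\qquad N=N_\alpha\circ f .
\]
Here $\Sigma_\alpha$ and $N_\alpha$ belong to Harper's operator. If $\alpha$ is of bounded type, $f$ can be taken in $C^{1+\gamma}$.
\end{theo}

The exceptional points are the collapsed gaps. No closeness to Harper's operator is assumed. By \cite{JM,AJM}, the theorem applies with $I=\R$ to the extended Harper's model with couplings $\lambda_2=1$, $\lambda_1+\lambda_3<1$.

\begin{rem}
By \cite[Lemmas 4.1 and 8.1]{BHJ}, the continuous spectrum of the quantum graph model of graphene is, in each Hill band, the image of $\Sigma_\alpha$ under a real analytic diffeomorphism. So the statements of Theorems \ref{T1} and \ref{T2} about the spectrum hold for that model as well, band by band, for every symmetric edge potential.
\end{rem}

\begin{rem}
Theorem \ref{T1} needs some arithmetic condition. Take $\nu=1$ and the shift of labels by $\alpha$. At a reduced fraction $p/q<1/2$ with $q$ even, the gap with label $\frac12-\frac pq$ is open and the one with label $\frac12$ is closed \cite{CEY}. By continuity of the spectrum and of the density of states, as $\alpha\to p/q$ the shift sends a gap of length bounded below to a gap whose length tends to zero. Hence the induced map is not bi-Lipschitz for Baire generic $\alpha\in(0,\frac12)$.
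\end{rem}

Scaling of the golden mean spectrum has long been observed numerically, see e.g.\ \cite{TK}. Rigorous renormalization began with Helffer and Sj\"ostrand \cite{HS}, following ideas of Wilkinson, and with Kerdelhu\'e \cite{Ke} for hexagonal symmetry. This semiclassical approach requires large partial quotients. Buslaev and Fedotov \cite{BuF} discovered that Harper's equation can be renormalized exactly within a family of trigonometric matrices of degree one. At the golden mean, Koch \cite{Ko1} and Koch and Koci\'c \cite{KK} constructed periodic orbits of renormalization, with numerical evidence that these govern the scaling of the spectrum. Koch \cite{Ko2} proved scaling and universality for transfer matrices in a class restricted by a symmetry. Recent results on the geometry of the spectrum are upper \cite{BJK1,BJK2} and lower \cite{QW} bounds on its dimension. To our knowledge, neither smooth self-similarity nor a dynamical description of $\Sigma_\alpha$ was known at any irrational flux. Theorem \ref{T2} is the analogue of what the trace map gives for the Fibonacci Hamiltonian \cite{DGY}.

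We do not prove hyperbolicity of a renormalization operator. We study instead the \emph{height} of each gap, the maximum of the Lyapunov exponent $L$ on it. Both lattice models are placed as lines in a surface of cocycles of degree one, on which each gap sweeps out an infinite strip. The main observation is that the Hamiltonian flow of $L$ on this surface is periodic, so that the area of $\{L<\ell\}$ is exactly proportional to $\ell$. This forces the height to vary slowly along each strip. We then show that every critical family, in particular a renormalized one, is conjugate to a curve in the surface, so its gaps have nearly the same heights. Finally, a quasiconformal argument turns closeness of heights into differentiability.

Several ingredients come from elsewhere. The surface is a version of the family in \cite{BuF}, in coordinates suggested by the Chalker--Coddington network \cite{CC} and the unitary almost Mathieu operator \cite{CFO}. The flow is integrated by the factorization method for Lax equations \cite{STS}. The renormalization step is that of \cite{BuF,AK}. The reduction to degree one is modelled on the straightening theorem of Douady and Hubbard \cite{DH}, and the last step on McMullen's rigidity at deep points \cite{Mc}. Gap heights, through their monotonicity in the coupling constant, are also the tool of Borgnia, Faust and Li \cite{BoF,BFL}. In particular, \cite{BoF} proves that all gaps of Harper's operator are open, a fact which we recover along the way.

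The paper is arranged in the following way. Section \ref{prelim} collects background, and Section \ref{surface} constructs the surface. Section \ref{main} states five main lemmas, which are proved in Sections \ref{secarea}--\ref{secren} and in the appendix. The three theorems are derived in Section \ref{spectral}.

\section{Preliminaries}\label{prelim}

We write $\zeta=e^{2\pi ix}$, also for complex $x$, and $R_\phi$ for the rotation by the angle $\phi$. We set
\[
d=1\ \ (\nu=1),\qquad d=2+\zeta+\zeta^{-1}\ \ (\nu=2).
\]
Positive constants $C,c_0,c_1,\dots$ may depend on $\alpha$. We drop $\alpha$ from $\Gamma_\alpha$ when it is fixed.

\subsection{Cocycles}
Identifying $\R^2$ with $\C$, we write a real matrix as $v\mapsto a_+v+a_-\bar v$. Its \emph{complex form} is $\left[\begin{smallmatrix}a_+&a_-\\ \bar a_-&\bar a_+\end{smallmatrix}\right]$, always written with square brackets.

A \emph{cocycle} is a real analytic map $A:\T\to M_2(\R)$ with $\det A=d$, such that $a_+$ has no zeros and has winding number zero. Since $|a_+|\ge|a_-|$, absence of zeros just means $A(x)\neq0$. Let $A^{(k)}(x)=A(x+(k-1)\alpha)\cdots A(x)$ and
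\[
L(A)=\lim_{k\to\infty}\frac1k\int_\T\log\|A^{(k)}(x)\|\dd x .
\]
The \emph{rotation number} $\rho(A)\in\R/2\pi\Z$ is the average angle by which $A$ turns a vector along almost every orbit. Here the angle from $v$ to $A(x)v$ is taken within $\pi/2$ of a continuous branch of $\arg a_+(x)$. In families we use continuous real lifts of $\rho$.

An analytic matrix function is \emph{dominated} if it has a continuous invariant splitting into two lines, one of which is uniformly more expanded than the other by some iterate. We use three standard facts.

\begin{enumerate}
\item[(F1)] $L$ is nonnegative and upper semicontinuous, and $\rho$ is continuous. A conjugation $B(x+\alpha)^{-1}A(x)B(x)$, with $B$ real and invertible and $B(x+1)=\pm B(x)$, preserves $L$ and replaces $\rho$ by $\pm\rho+\mathrm{const}$. The sign is that of $\det B$, and the constant depends only on the homotopy class of $B$. For $B=R_{\pi x}$ the result is $\rho-\pi\alpha$.
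\item[(F2)] Domination is an open condition, under which the splitting and $L$ depend analytically on $x$ and on parameters \cite[Section 6]{AJS}. A dominated cocycle has $L>0$ and $\rho\in\pi(\Z+j\alpha)$, where $j$ is the degree of the dominant line as a map to $\R\mathbb P^1$.
\item[(F3)] The function $\epsilon\mapsto L(A(\cdot+i\epsilon))$ is convex and piecewise affine. If the two Lyapunov exponents of $A(\cdot+i\epsilon_0)$ differ, then $A(\cdot+i\epsilon_0)$ is dominated if and only if this function is affine near $\epsilon_0$. In that case its slope is in $2\pi\Z$. Invertibility of $A$ is not required \cite[Theorems 1.2 and 1.4]{AJS}.
\end{enumerate}

\subsection{The two lattice models}\label{models}
Put
\[
J_t=\begin{pmatrix}t+\zeta+\zeta^{-1}&-1\\ d&0\end{pmatrix},\qquad
K_E=\begin{pmatrix}d-E^2&-E\\ E&1\end{pmatrix}.
\]
For $\nu=1$, the cocycle of Harper's operator is $J_{-E}$. For $\nu=2$, the square of \eqref{Q} reduces to $3$ plus the Jacobi matrix with diagonal $\zeta+\zeta^{-1}$ and off-diagonal $1+\zeta^{-1}$ \cite[Lemma 5.2]{BHJ}. Its characteristic polynomials are generated by $J_{3-E^2}$. For $E\ne0$,
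\begin{equation}\label{KJ}
K_E=\begin{pmatrix}E&0\\-1&1\end{pmatrix}J_{3-E^2}\begin{pmatrix}E&0\\-1&1\end{pmatrix}^{-1},
\end{equation}
and we take $K_E$ as the cocycle of graphene. In both cases, oscillation theory and the Thouless formula give $\rho(E)=\pi N_\alpha(E)$ and $L(E)=\int\log|E-E'|\dd N_\alpha(E')$.

\subsection{Combs}\label{combs}
A \emph{spectral pair} on an open interval $I$ consists of a continuous nondecreasing function $\rho$ on $\R$ and a function $L\ge0$ on $\C$, with the following two properties. First, $\mathrm d\rho$ is nonzero and is either compactly supported or $2\pi$-periodic, and accordingly
\[
L(z)=\mathrm{const}+\frac1\pi\int\log|z-E|\dd\rho(E)
\quad\text{or}\quad
L(z)=\mathrm{const}+\frac1\pi\int_0^{2\pi}\log\Big|\sin\frac{z-E}2\Big|\dd\rho(E).
\]
Second, $L=0$ on $\Sigma=I\cap\supp\mathrm d\rho$.

Then $L$ is continuous at the points of $I$. In the gaps of $\Sigma$ it is positive and satisfies
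\begin{equation}\label{concave}
-L''(x)=\frac1\pi\int_\R\frac{\mathrm d\rho(E)}{(x-E)^2}>0 .
\end{equation}
The \emph{height} of the label $\lambda$ is $h(\lambda)=\sup\{L(E):E\in I,\ \rho(E)=\pi\lambda\}$, and its \emph{tooth} is the vertical segment from $\pi\lambda$ to $\pi\lambda+ih(\lambda)$.

Let $W$ be the holomorphic function in the upper half-plane with boundary values $\rho+iL$. It is univalent, since $\Re W'=\partial_yL>0$. Let $J$ be a component of $\{E:L(E)<y\}$ with compact closure in $I$. Following the boundary shows that $W$ maps
\begin{equation}\label{box}
V=\{z:\ \Re z\in J,\ \Im z>0,\ L(z)<y\}
\end{equation}
onto the open rectangle with base $\rho(J)$ and height $y$, with the teeth removed. Likewise, for a periodic pair on $\R$, $W$ maps the upper half-plane onto the upper half-plane with all teeth removed. This domain is the \emph{comb} of Marchenko and Ostrovskii \cite{MO}.

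\subsection{Continued fraction expansion}\label{cf}
The points $j\alpha$, $0\le j<q_k$, leave no gap longer than $2/q_k$ in $\T$. Also $\operatorname{dist}(j\alpha,\Z)\ge1/(2q_k)$ for $0<j<q_k$, and $q_{k+2}\ge2q_k$.

The set $\cD$ is invariant under $\mathrm{GL}_2(\Z)$, and for $\alpha\in\cD$ we have $q_{k+1}\le C_\varepsilon q_k^{1+\varepsilon}$ for every $\varepsilon>0$. In particular such $\alpha$ is Diophantine. Thus a periodic function of mean zero, holomorphic near a horizontal line, is a coboundary $\phi(x+\alpha)-\phi(x)$, with holomorphic dependence on parameters.

\section{Cocycles of degree one}\label{surface}

\subsection{Normal forms}
Let $\cP$ be the space of real matrix functions $A=A_{-1}\zeta^{-1}+A_0+A_1\zeta$, and put
\[
\cA=\{A\in\cP:\ \det A=d,\ \tr A_1=1\},\qquad t=\tr A_0,\qquad n=\tr(A_1A_{-1}).
\]
With $c=\cos\eta$ and $s=\sin\eta$, $0<\eta<\pi/2$, define
\begin{equation}\label{model}
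A_{\eta,\theta}=\frac1{s^\nu c}\begin{bmatrix}1&c\\c&1\end{bmatrix}\begin{bmatrix}e^{i\theta}&b\\ \bar b&e^{-i\theta}\end{bmatrix},
\qquad b=\begin{cases}s\zeta,&\nu=1,\\ s^2\zeta-c^2,&\nu=2.\end{cases}
\end{equation}
Since $1-|b|^2=s^{2\nu-2}c^2d$, this is a cocycle in $\cA$. It has $A_1=c^{-1}\left[\begin{smallmatrix}0&1\\0&c\end{smallmatrix}\right]$ and $A_{-1}=c^{-1}\left[\begin{smallmatrix}c&0\\1&0\end{smallmatrix}\right]$, and
\begin{equation}\label{inv}
n=\frac1{c^2},\qquad t=\frac{2\cos\theta-2(\nu-1)c^3}{s^\nu c},\qquad
\tr(A_0[A_1,A_{-1}])=\frac{2is^{2-\nu}\sin\theta}{c^3}.
\end{equation}
As $\arg a_+$ is within $\pi/2$ of $\theta$, its rotation number has a continuous lift with $|\rho-\theta|\le\pi$. We fix this lift.

\begin{lemm}\label{normal}
Let $A\in\cA$.
\begin{enumerate}
\item $A$ is dominated if and only if $L(A)>0$, and $A(\cdot+i\epsilon)$ is dominated if $2\pi|\epsilon|>L(A)$. For this, $|\tr A_1|=1$ is enough.
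\item If $n>1$, then $A$ is conjugate by a constant real matrix to $A_{\eta,\theta}$, where $\eta$ and $e^{i\theta}$ depend analytically on $A$.
\item If $n=1$, then $A$ is conjugate by a constant real matrix to $J_t$, unless $\nu=2$ and $t=3$. In that case $L(A)=0$.
\item If $n<1$, then $A$ is conjugate by a constant real matrix to $v\mapsto(\zeta^{-1}+\nu-1)v$, which is not a cocycle and has $L=0$; or else $\nu=2$ and $A$ is so conjugate to \eqref{model} with $c>1$ and $s^2=1-c^2$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1). At $\zeta=0$ the matrix $\zeta A$ has eigenvalues of modulus $1$ and $0$. So $L(A(\cdot+i\epsilon))=2\pi|\epsilon|$ for large $|\epsilon|$, and by convexity it is at least $2\pi|\epsilon|$ everywhere. The two exponents have sum $2\pi(\nu-1)|\epsilon|$, so they differ for $\epsilon\neq0$. By (F3), $L(A(\cdot+i\epsilon))=\max(L(A),2\pi|\epsilon|)$, and the claims follow from (F2) and (F3).

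(2) and (4). The matrix $A_1$ has rank one, and $\det(A_1+A_{-1})=1-n$. If $n\ne1$, the kernel of $A_1$ is therefore not real. After a real conjugation, $A_1=\left[\begin{smallmatrix}0&p\\0&1\end{smallmatrix}\right]$ with $p=\sqrt n\ge0$. For $p>0$ this conjugation is unique up to a scalar. If $p=0$, the equation $\det A=d$ gives the first case of (4). If $p>0$, put $c=1/p$ and $s^2=1-c^2$. Then
\[
\begin{bmatrix}1&c\\c&1\end{bmatrix}^{-1}A:\ v\mapsto a_0v+(b_0+\zeta/c)\bar v
\]
has determinant $d/s^2$. This forces $b_0=-(\nu-1)c/s^2$ and $|a_0|^2=(s^{2\nu}c^2)^{-1}$. We obtain \eqref{model}, and $c>1$ is impossible for $\nu=1$.

(3). Now $A_1$ has a real kernel or a real image. If the kernel is real, we may assume that the second column of $A$ is constant. If the upper right entry vanishes, then $\det A=d$ forces $\nu=2$ and the diagonal $(d,1)$, so that $t=3$ and $L=0$. Otherwise $A=J_t$ in the basis $(-Ae_2,e_2)$. A real image leads in the same way to the transpose $J_t^{\mathsf T}$. We have $BJ_t=J_t^{\mathsf T}B$, with $B=\diag(1,-1)$ for $\nu=1$ and $B=\left(\begin{smallmatrix}t-2&-1\\-1&1\end{smallmatrix}\right)$ for $\nu=2$. The latter is invertible unless $t=3$, and $J_3$ is triangular with diagonal $(d,1)$ in a suitable constant basis.
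\end{proof}

\subsection{The limits $\eta\to0$ and $\eta\to\pi/2$}
Put
\[
p_0(\theta)=2\cos\theta-2(\nu-1),\qquad p_1(\theta)=2\cos(\theta-\pi\alpha).
\]
Let $w=p_0/s^\nu$ near the end $\eta=0$, and $w=p_1/c$ near the end $\eta=\pi/2$. The points $(0,\theta)$ with $p_0(\theta)=0$ and $(\pi/2,\theta)$ with $p_1(\theta)=0$ are called \emph{special}. Let $J'_t$ be $J_t$ with its upper left entry replaced by $t+2\cos(2\pi x-\pi\alpha)$.

\begin{lemm}\label{ends}
Put $\check A_{\eta,\theta}(x)=R_{-\pi(x+\alpha)}A_{\eta,\theta}(x)R_{\pi x}\in\cP$. The following holds for $A_{\eta,\theta}$ near $\eta=0$, and for $\check A_{\eta,\theta}$ near $\eta=\pi/2$.
\begin{enumerate}
\item After a constant conjugation, the matrix equals $\diag(w,0)+O(1+|w|^{1/2})$. For $\nu=2$ this is also true as $c\downarrow1$. In particular $L=\log^+|w|+O(1)$, and $L=\log|w|+o(1)$ as $|w|\to\infty$.
\item Near a special point $(\eta_*,\theta_*)$, put $\theta=\theta_*+|\eta-\eta_*|\mu$. After a constant conjugation, the matrix extends analytically in $(\eta,\mu)$ across $\eta=\eta_*$. The determinant of this conjugation changes sign at $\eta_*$.
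\item The limit at $\eta=\eta_*$ is $J_{-2\mu}$ for $\nu=1$ and the point $(0,\pi/2)$, and $K_\mu$ for $\nu=2$ and the point $(0,0)$. At the point $(\pi/2,\pi\alpha+\pi/2)$ it is conjugate to $J'_{-2\mu}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Conjugating the real form of \eqref{model} by $\diag(s/(1+c),1)$ gives
\[
\frac1{s^\nu c}\begin{pmatrix}(1+c)(\cos\theta+\Re b)&s(\Im b-\sin\theta)\\ s(\Im b+\sin\theta)&(1-c)(\cos\theta-\Re b)\end{pmatrix}.
\]
All claims at $\eta=0$ can be read off from this, using $\sin^2\theta\le|p_0(\theta)|$ when $\nu=2$. For $c>1$, use $|s|$ in the conjugation.

At $\eta=\pi/2$, put $\psi=\theta-\pi\alpha$ and $\chi=e^{-i\pi\alpha}\zeta^{-1}$. Passing to $\check A$ multiplies $a_+$ by $e^{-i\pi\alpha}$ and $a_-$ by $\chi$. A constant rotation multiplies $a_-$ further by $e^{i(\pi\alpha-\psi)}$, and then
\[
a_+=c^{-1}e^{i\psi}+\chi+O(c),\qquad a_-=c^{-1}e^{-i\psi}+e^{-2i\psi}\chi+O(c).
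\]
The real form is $M=\frac2c\left(\begin{smallmatrix}\cos\psi&-\sin\psi\\0&0\end{smallmatrix}\right)+O(1)$. If $|\sin\psi|\ge\frac12$, then
\[
M_{21}=(M_{11}M_{22}-d)/M_{12}=O(c(1+|w|)).
\]
Otherwise $M_{12}=O(|w|)$. In both cases $\|M_{12}\|_\infty\|M_{21}\|_\infty=O(1+|w|)$, and a diagonal conjugation gives (1). Near a special point, conjugation by $\diag(c/2,1)$ gives (2).

For $\psi=\pi/2+(\pi/2-\eta)\mu$, the limit $M$ has first row $(-2\mu,-1)$ and lower right entry $2\cos(2\pi x+\pi\alpha)$. In the basis $(M(x-\alpha)e_2,-e_2)$ it becomes $J'_{-2\mu}$.
\end{proof}

\subsection{The surface}
For $\lambda=m+j\alpha\in\Gamma$ let $O_\lambda=(j\pi/2,\pi\lambda)$, a point of the $(\eta,\theta)$-plane. The half-turns about these points generate the group $G=\{P\mapsto\pm P+2O_\lambda\}$, which has the fundamental domain
\[
\mathcal F=(0,\pi/2)\times[0,2\pi).
\]
We extend $L$ and $\rho$ to $\{\eta\notin\frac\pi2\Z\}$, by requiring that $L$ be $G$-invariant and that $\rho$ transform like the coordinate $\theta$. Images of special points under $G$ are also called special.

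The \emph{surface} $S$ is obtained from $\{\eta\notin\frac\pi2\Z\}$ by adding, for each special point, the line $\eta=\eta_*$ of the chart $(\eta,\mu)$, where $\theta=\theta_*+|\eta-\eta_*|\mu$. It is a real analytic surface, with the $G$-invariant analytic area form
\[
\omega=\frac{\mathrm d\eta\wedge\mathrm d\theta}{|sc|}=\frac{|\eta-\eta_*|}{|sc|}\dd\eta\wedge\mathrm d\mu .
\]
The level sets of $\eta$ are called \emph{verticals}. For $\eta\in\frac\pi2\Z$, a vertical is an ordered sequence of added lines.

The point $O_\lambda$ is special exactly when $\lambda\notin\Gamma^\circ$. For $\lambda\in\Gamma^\circ$ it is the midpoint of two consecutive special points on its line, and the segment between them is missing from $S$. Fix a large $w_0$. The \emph{collar} of $\lambda$ is the region $|w|>w_0$ which surrounds this segment. By Lemma \ref{ends}(1) and (F1), $\rho\equiv\pi\lambda$ modulo $2\pi$ there. Since $|\rho-\theta|\le\pi$,
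\begin{equation}\label{collar}
\rho=\pi\lambda\quad\text{on the collar of }\lambda .
\end{equation}
The complement of the collars is compact modulo $G$.

\begin{lemm}\label{S}
The functions $L$ and $\rho$ extend continuously to $S$, and $\rho$ is nondecreasing on verticals. On $\{L>0\}$, $\rho$ is locally constant, and $L$ is real analytic with negative second derivative along verticals. On each vertical with $\eta\notin\frac\pi2\Z$, $(L,\rho)$ is a periodic spectral pair.
\end{lemm}

\begin{proof}
We begin with the last claim. The second factor of \eqref{model} is $D\left[\begin{smallmatrix}1&b\\ \bar b&1\end{smallmatrix}\right]D$ with $D=\diag(e^{i\theta/2},e^{-i\theta/2})$. For $\Im\theta\ge0$, all factors preserve the cone $|v_1|\le|v_2|$, and $D$ contracts it if $\Im\theta>0$. So, for almost every $x$, the lower right entry $P_k$ of $A^{(k)}$ has no zeros in $\Im\theta\ge0$. The functions $\frac ik\int\log P_k\dd x$ converge in $\Im\theta>0$ to a holomorphic $W$ with $\Im W=L$, and $\Re W-\Re\theta$ is bounded, with boundary values $\rho-\theta$. As $L$ is subharmonic and $L(\bar\theta)=L(\theta)$, its Riesz measure is $\mathrm d\rho/\pi$. This is the formula of Section \ref{combs}. By Lemma \ref{normal}(1) and (F2), $L=0$ on $\supp\mathrm d\rho$.

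Formula \eqref{model} makes sense for all $\eta\notin\frac\pi2\Z$. We have $A_{-\eta,\theta}=A_{\eta,\theta+\nu\pi}$, and $A_{\pi-\eta,\theta}$ is conjugate to $A_{\eta,\theta+\pi}$ by $R_{\pi/2}$. Consider the family of Lemma \ref{ends}(2) at a point $P$ beyond $\eta_*$. By these identities it is conjugate, with negative determinant, to the cocycle at the image of $P$ under a half-turn of $G$. Thus on both sides of $\eta_*$ the family has Lyapunov exponent $L$ and rotation number $\rho+\mathrm{const}$. The two constants agree, by \eqref{collar} for large $\mu$.

Now (F1), (F2) and Lemma \ref{normal}(1) give the continuity and analyticity. Finally, \eqref{concave} holds in the variable $\mu$ for $\eta\ne\eta_*$. Its right side stays bounded below as $\eta\to\eta_*$, because by \eqref{collar} $\rho$ increases by at least $\pi$ over a bounded interval of $\mu$.
\end{proof}

\section{Main lemmas}\label{main}

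Let $U_\lambda=\{P\in S:L(P)>0,\ \rho(P)=\pi\lambda\}$. A vertical with $\eta\notin\frac\pi2\Z$ meets $U_\lambda$ in at most one gap. We let $g_\lambda(\eta)$ be its length divided by $|sc|$, so that $\int g_\lambda\dd\eta$ is an $\omega$-area. By concavity and continuity, an added line also meets $U_\lambda$ in at most one interval.

Let $h_\lambda(\eta)$ be the supremum of $L$ over the points of the vertical $\eta$ at which $\rho=\pi\lambda$, and put
\[
H_\alpha(\lambda)=h_\lambda(0).
\]
By Lemma \ref{ends}(3), for $1-\nu<\lambda<1$ this is the height of the label $\lambda$ for $\Sigma_\alpha$. The first lemma describes the sets $U_\lambda$ and their area.

\begin{lemm}\label{area}
Let $\alpha$ be irrational. Then $U_\lambda\ne\emptyset$ if and only if $\lambda\in\Gamma^\circ$. For $\lambda=m+j\alpha\in\Gamma^\circ$ we have $h_\lambda(\eta)=\varphi_\lambda(|\eta-j\pi/2|)$, where $\varphi_\lambda$ is a decreasing homeomorphism of $(0,\infty)$ which depends only on $\lambda$ modulo $2\Gamma$. Moreover,
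\begin{equation}\label{areaid}
\omega(\mathcal F\cap\{L<\ell\})=2\pi(1+1/\nu)\,\ell\qquad\text{for all }\ell>0,
\end{equation}
and for $j\pi/2<\eta_1<\eta_2$,
\begin{equation}\label{drop}
\big(h_\lambda(\eta_1)-h_\lambda(\eta_2)\big)^2\le C\,h_\lambda(\eta_1)\int_{\eta_1}^{\eta_2}g_\lambda\dd\eta .
\end{equation}
\end{lemm}

The second lemma says that small heights hardly depend on the vertical.

\begin{lemm}\label{slow}
Let $\alpha\in\cD$. There is $\gamma>0$ with the following properties.
\begin{enumerate}
\item For every $R$ there is $C_R$ such that $|h_\lambda(\eta')-h_\lambda(\eta)|\le C_Rh_\lambda(\eta)^{1+\gamma}$ whenever $|\eta-\eta'|\le R$ and $h_\lambda(\eta)\le1/C_R$.
\item The bounded gap of $\Sigma_\alpha$ with label $\lambda$ has length at most $CH_\alpha(\lambda)^{1+\gamma}$.
\item For every $\varepsilon>0$, the function $h=H_\alpha$ satisfies
\begin{equation}\label{sep}
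|\lambda-\lambda'|\ge C_\varepsilon^{-1}\min\big(h(\lambda),h(\lambda'),1\big)^{1+\varepsilon}\qquad(\lambda\ne\lambda').
\end{equation}
If $\alpha$ is of bounded type, this holds with $\varepsilon=0$, and $H_\alpha(m+j\alpha)\le C/|j|$.
\end{enumerate}
\end{lemm}

For two height functions on a bounded set of labels, we write $h\simeq h'$ if there are $C,\gamma>0$ such that
\[
|h'(\lambda)-h(\lambda)|\le Ch(\lambda)^{1+\gamma}\quad\text{for all but finitely many }\lambda .
\]
Only finitely many heights exceed a given positive number, so this is an equivalence relation.

\begin{defi}\label{critical}
A real analytic family of cocycles $A_E$ is \emph{critical} at $E_0$ if, for all small $\delta>0$, there is an invertible $1$-periodic matrix $F(x,E)$, holomorphic near $\{\Im x=\delta\}\times\{E_0\}$, such that
\[
A_E(x)F(x,E)=F(x+\alpha,E)\diag\big(\kappa_1(E)\zeta^{-1},\ \kappa_2(E)\zeta^{2-\nu}\big).
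\]
Here $|\kappa_1|=|\kappa_2|=1$ for real $E$. If $\nu=2$ we also require $\kappa_2=1$.
\end{defi}

The next two lemmas show that the heights are universal, and that they are covariant under renormalization.

\begin{lemm}\label{straight}
Let $\alpha\in\cD$ and let $A_E$ be critical at $E_0$. Suppose that $L(A_E)$ and $\rho(A_E)+\mathrm{const}$ are given near $E_0$ by a spectral pair $(L,\rho)$ whose gaps have labels in $\Gamma^\circ$. If $\nu=2$, suppose also that every point of $\Gamma^\circ$ in the range of $\rho/\pi$ labels a gap. Then the heights of this pair satisfy $h\simeq H_\alpha$ on $\rho(I_0)/\pi$, for some neighbourhood $I_0$ of $E_0$.
\end{lemm}

\begin{lemm}\label{ren}
Let $\alpha\in\cD$, $\kappa\Gamma_\alpha=\Gamma_{\alpha'}$ and $\lambda_0\in\nu\Gamma_{\alpha'}$. Then
$H_{\alpha'}(\kappa\lambda+\lambda_0)\simeq|\kappa|H_\alpha(\lambda)$ on every bounded set of labels.
\end{lemm}

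The last lemma passes from heights to spectra.

\begin{lemm}\label{rigid}
For $i=1,2$, let $(L_i,\rho_i)$ be a spectral pair near $x_i\in\Sigma_i$, where $\Sigma_i$ is nowhere dense and $\rho_1(x_1)=\rho_2(x_2)$. Assume that the $x_i$ are both left endpoints of gaps, or both right endpoints, or that neither is an endpoint. Assume that, on the labels attained near $x_1$, we have $h_1\simeq h_2$ and $h_1$ satisfies \eqref{sep} for all $\varepsilon>0$.

Then there is an increasing homeomorphism $f$ between neighbourhoods of $x_1$ and $x_2$ with $\rho_2\circ f=\rho_1$, such that $(f(a)-f(b))/(a-b)$ extends to a positive continuous function on $\Sigma_1\times\Sigma_1$ near $(x_1,x_1)$. This function is H\"older continuous if \eqref{sep} holds with $\varepsilon=0$.
\end{lemm}

\section{Proof of Lemma \ref{area}}\label{secarea}

\subsection{A periodic flow}
Let $P_-,P_0,P_+$ be the projections on the negative, zero and positive Fourier modes, and let $\cH=i(P_+-P_-)$. For $A\in\cP$ and a real analytic matrix function $Z$, set
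\[
V_Z=\cH(AZ)\,A-A\,\cH(ZA).
\]
Replacing $\cH$ by $\cH-i=-i(2P_-+P_0)$ does not change $V_Z$. So $V_Z$ has no modes above the first, and being real it lies in $\cP$.

A \emph{gradient} of a function $f$ on $\cP$ is any $\nabla f$ with $\mathrm df(V)=\int\tr(\nabla f\,V)\dd x$ for $V\in\cP$. The bracket
\[
\{f_1,f_2\}=\mathrm df_1(V_{\nabla f_2})=\int\tr\big(A\nabla f_1\,\cH(A\nabla f_2)-\nabla f_1A\,\cH(\nabla f_2A)\big)\dd x
\]
is antisymmetric, because $\cH$ is.

Suppose that $f$ is invariant under constant conjugations. Then $P_0(A\nabla f)=P_0(\nabla fA)$, so the coefficient of $\zeta$ in $V_{\nabla f}$ is a commutator with $A_1$. Also, the derivative of $\det A$ along $V_Z$ is $\det A\cdot\cH(\tr AZ-\tr ZA)=0$. Hence the flow of $V_{\nabla f}$ preserves $\cA$.

Let $A\in\cA$ be dominated, and let $\Pi(x)$ be the projection on the dominant line along the other one. Let $Z(x)$ invert $A(x)$ on the dominant line at $x+\alpha$ and vanish on the other line. Then $Z=\nabla L$, $ZA=\Pi$ and $AZ=\Pi(\cdot+\alpha)$. So the equation $\dot A=V_{\nabla L}$ reads
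\begin{equation}\label{lax}
\dot A(x)=X(x+\alpha)A(x)-A(x)X(x),\qquad X=\cH\Pi .
\end{equation}

\begin{lemm}\label{flow}
Let $A\in\cA$ with $L(A)>0$, and let $A^\tau$ be the solution of \eqref{lax} starting at $A$.
\begin{enumerate}
\item $A^\tau$ is conjugate to $A$, and $n(A^\tau)$ is the restriction of a meromorphic function on $\C$ with period $\pi$.
\item If the solution exists for $0\le\tau\le\pi$, then $\rho(A)\in\pi\Z$.
\item On $\{n>1\}$, the flow projects to the Hamiltonian flow of $L$ for the form $\omega$, that is, $\dot\eta=-sc\,\partial_\theta L$ and $\dot\theta=sc\,\partial_\eta L$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1). Write $\Pi$ for the initial projection, and $\Pi^\tau$, $X^\tau$ for the objects at time $\tau$. Solve $\dot B=X^\tau B$ with $B=I$ at $\tau=0$. Then $B(x)\in\mathrm{SL}_2(\R)$, $A^\tau(x)=B(x+\alpha)A(x)B(x)^{-1}$ and $\Pi^\tau=B\Pi B^{-1}$. The matrices $B_\pm=Be^{\pm i\tau\Pi}$ also conjugate $A$ to $A^\tau$, and
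\[
\dot B_\pm=\big((\cH\pm i)\Pi^\tau\big)B_\pm=\pm i\big((2P_\pm+P_0)\Pi^\tau\big)B_\pm .
\]
So $B_+$ is holomorphic and invertible in $|\zeta|\le1$, the same is true of $B_-$ in $1\le|\zeta|\le\infty$, and
\begin{equation}\label{fact}
B_-^{-1}B_+=e^{2i\tau\Pi}=I+(e^{2i\tau}-1)\Pi .
\end{equation}
It follows that $\Psi=B_+^{-1}B_-(\infty)$ solves $(P_0+P_+)(e^{2i\tau\Pi}\Psi)=I$.

The Toeplitz operator on the left acts on absolutely convergent power series. It is Fredholm for every $\tau\in\C$, because its symbol is invertible. It is entire and $\pi$-periodic in $\tau$, and it is the identity at $\tau=0$. By the analytic Fredholm theorem, $\Psi$ extends to a $\pi$-periodic meromorphic function of $\tau$. So does $\Psi^{-1}$, since $\det\Psi=e^{-2i\tau}$. Finally, $\Psi(x+\alpha)^{-1}A(x)\Psi(x)$ is conjugate to $A^\tau$ by a constant matrix, so it has the same $n$.

(2). At $\tau=\pi$, \eqref{fact} gives $B_+=B_-$, so this matrix is constant and $B=B_+(I-2\Pi)$. The loop $x\mapsto B(x)$ is null-homotopic in $\mathrm{SL}_2(\R)$, hence so is the loop of reflections $I-2\Pi(x)$ in $\mathrm{GL}_2(\R)$. The class of the latter is the degree of the dominant line. Now apply (F2).

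(3). We have $\nabla t=I$ and $V_I=i[A_1\zeta-A_{-1}\zeta^{-1},A]$. By \eqref{inv},
\[
y:=\{n,t\}=-2i\tr(A_0[A_1,A_{-1}])=\frac{4s^{2-\nu}\sin\theta}{c^3},\qquad \mathrm dt\wedge\mathrm dn=y\,\omega .
\]
Where $y\ne0$, the restriction of $L$ to $\cA$ is locally a function of $(t,n)$, by Lemma \ref{normal}(2). The flows of $V_{\nabla t}$ and $V_{\nabla n}$ preserve $\cA$, so antisymmetry gives
\[
\dot n=-\{L,n\}=y\,\partial_tL,\qquad \dot t=-\{L,t\}=-y\,\partial_nL .
\]
These are Hamilton's equations for $\omega$. They extend to $y=0$ by continuity.
\end{proof}

The Hamiltonian flow of $L$ is real analytic on $S\cap\{L>0\}$ and commutes with $G$. Since $n=1/\cos^2\eta$, analytic continuation in $\tau$ gives the following:
\begin{equation}\label{period}
\text{along every trajectory in $S\cap\{L>0\}$, the function $\cos^2\eta$ has period $\pi$.}
\end{equation}

We will also need to know that the rest of $\cA$ carries no interesting gaps.

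\begin{lemm}\label{island}
Let $\nu=2$, and let $A\in\cA$ have $L(A)>0$. If $n<1$, or if $n=1$ and $t>3$, then $\rho(A)\in\pi\Z$.
\end{lemm}

\begin{proof}
By \eqref{inv}, we have $t\le3+o(1)$ as $n\downarrow1$, and $t\ge3+o(1)$ as $n\uparrow1$. Also $L=0$ when $(n,t)=(1,3)$. So the set in question is open and closed in $\cA\cap\{L>0\}$, and $A^\tau$ stays in it.

After constant conjugations, the matrices $A^\tau$ lie in a bounded subset of $\cA$. Indeed, \eqref{model} is bounded for $c\ge c_1>1$. For $c$ near $1$, the value of $L$ bounds $w$, and Lemma \ref{ends}(1) applies. For $n=1$, the value of $L$ bounds $t$.

The closure of this bounded set has $L\ge L(A)$, so it consists of dominated matrices. Since \eqref{lax} commutes with constant conjugations, the time of existence starting from $A^\tau$ is bounded below uniformly in $\tau$. So the solution is global, and Lemma \ref{flow}(2) applies.
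\end{proof}

\subsection{Estimates on a single gap}

\begin{lemm}\label{single}
Consider a gap on a vertical with $\eta\notin\frac\pi2\Z$, and write $h=h_\lambda(\eta)$ and $g=g_\lambda(\eta)$. The constants below do not depend on $\eta$ or $\lambda$.
\begin{enumerate}
\item $L^{3/2}$ is concave in the gap.
\item There is a point $z_0$ in the upper half-plane with $L(z_0)\ge c_0$, from which the gap has harmonic measure $\frac1\pi\arctan g$.
\item If $h$ is small, then $g\le Ch$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1). We have $\log|1+x|\le x+x^2/2$ for all real $x$. So for $\theta$ in the gap and all real $u$, the formulas of Section \ref{combs} give
\[
0\le L(\theta+u)\le L(\theta)+uL'(\theta)+\tfrac12u^2|L''(\theta)| .
\]
Hence $(L')^2\le2L|L''|$, which is the claim.

(2). Take $z_0=\theta_0+i|sc|$, where $\theta_0$ is an endpoint of the gap. The interval $|\theta-\theta_0|\le C|sc|$ has $\mathrm d\rho$-mass at least $\pi$. When $|sc|$ is small this follows from \eqref{collar}, because $\theta_0$ is outside the collars. Otherwise it follows from periodicity. Therefore
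\[
L(z_0)=\frac1{2\pi}\int\log\Big(1+\frac{(sc)^2}{(\theta-\theta_0)^2}\Big)\dd\rho(\theta)\ge c_0 .
\]

(3). By conformal invariance, $\frac1\pi\arctan g$ is the harmonic measure of the tooth in the comb, seen from $W(z_0)$. It is at most the harmonic measure, in the half-plane, of the half-disc of radius $h$ about the foot of the tooth. This is at most $Ch/c_0$.
\end{proof}

\subsection{The strips}
Fix $\lambda=m+j\alpha\in\Gamma^\circ$ and put $\eta_0=j\pi/2$. The set $U_\lambda$ is symmetric about $O_\lambda$ and contains the collar of $\lambda$. So $\varphi(r)=h_\lambda(\eta_0\pm r)$ tends to infinity as $r\downarrow0$. By $G$-invariance, $\varphi$ depends only on $\lambda$ modulo $2\Gamma$.

Let $(0,r_\infty)$ be the maximal interval on which $\varphi>0$. There the maximum of $L$ in the gap is nondegenerate, by Lemma \ref{S}. So it is attained along an analytic curve, the \emph{ridge}, and $\varphi$ is analytic.

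\smallskip\noindent\textbf{Step 1: $\varphi(r)\to0$ as $r\uparrow r_\infty$.}
As $r\uparrow r_\infty$, the ridge stays outside the collars, hence in a compact set modulo $G$. Suppose that it has a limit point there with $L>0$. Near that point $\rho$ is constant. If $r_\infty<\infty$, the point belongs to $U_\lambda$, contrary to maximality. If $r_\infty=\infty$, the translates of the ridge points carry infinitely many different labels, since $\alpha$ is irrational. This is again a contradiction.

\smallskip\noindent\textbf{Step 2: $\varphi'<0$.}
Otherwise let $r$ be the first critical point of $\varphi$, and let $\ell=\varphi(r)$. The part of $U_\lambda\cap\{L=\ell\}$ with $|\eta-\eta_0|\le r$ is compact. On it, $\dot\eta$ vanishes only at the two ridge points with $|\eta-\eta_0|=r$, and these are fixed by the flow. So along any other trajectory in this set, $\eta$ is strictly monotone and bounded for all time. This contradicts \eqref{period}.

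\smallskip\noindent\textbf{Step 3: the period is constant.}
By Steps 1 and 2, for each $\ell>0$ the set $U_\lambda\cap\{L=\ell,\ |\eta-\eta_0|<r_\infty\}$ is a single closed trajectory. Its period is continuous in $\ell$, and by \eqref{period} it is a rational multiple of $\pi$. So it is a constant $2T_\lambda$. By symmetry, the time spent in $\eta>\eta_0$ is
\[
T_\lambda=\int_{\eta_0}^{\eta_0+\varphi^{-1}(\ell)}k(\eta,\ell)\dd\eta,\qquad
k(\eta,\ell)=\frac1{|sc|}\sum_\pm\frac1{|\partial_\theta L(\eta,\theta_\pm)|},
\]
where $\theta_\pm$ are the two points of the gap at which $L=\ell$. Moreover, $k\dd\eta\dd\ell$ is the element of $\omega$-area.

\smallskip\noindent\textbf{Step 4: proof of \eqref{drop}, and $r_\infty=\infty$.}
By Lemma \ref{single}(1), $k(\eta,\ell)/\sqrt\ell$ is nondecreasing in $\ell$. Let $\eta_0<\eta_1<\eta_2<\eta_0+r_\infty$, write $h_i=h_\lambda(\eta_i)$, and let $h_2<\ell<h_1$. Then
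\[
\int_{\eta_0}^{\eta_1}k(\eta,\ell)\dd\eta\le\sqrt{\ell/h_1}\int_{\eta_0}^{\eta_1}k(\eta,h_1)\dd\eta=T_\lambda\sqrt{\ell/h_1}.
\]
The rest of the time $T_\lambda$ is spent in $\eta_1<\eta<\eta_2$. Integrating over $\ell$, we get
\[
\int_{\eta_1}^{\eta_2}g_\lambda\dd\eta\ge T_\lambda\int_{h_2}^{h_1}\big(1-\sqrt{\ell/h_1}\big)\dd\ell\ge T_\lambda\frac{(h_1-h_2)^2}{4h_1}.
\]
This is \eqref{drop}, since $\Gamma/2\Gamma$ is finite.

Suppose that $r_\infty<\infty$, and let $\eta_2\uparrow\eta_0+r_\infty$. By Step 1 and Lemma \ref{single}(3), we get $h_1\le Ch_1(\eta_0+r_\infty-\eta_1)$ for $\eta_1$ close to $\eta_0+r_\infty$. This is absurd, so $r_\infty=\infty$.

\smallskip\noindent\textbf{Step 5: there are no other gaps.}
Let $\mathcal R$ be the part of $\mathcal F$ outside the strips $U_\lambda$, $\lambda\in\Gamma^\circ$. It misses the collars, so $L$ is bounded on it. Modulo $G$, the rest of $\mathcal F$ consists of one half-strip for each class of $\Gamma^\circ$ modulo $2\Gamma$. By Step 3,
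\begin{equation}\label{count}
\omega(\mathcal F\cap\{L<\ell\})=\ell\sum_{\text{classes}}T_\lambda+\omega(\mathcal R\cap\{L<\ell\}).
\end{equation}

We compute the left side as $\ell\to\infty$. With $u=\log\tan\eta$ we have $\omega=\mathrm du\wedge\mathrm d\theta$. By Lemma \ref{ends}(1), if $p_0(\theta)p_1(\theta)\ne0$, the set $\{u:L<\ell\}$ has length
\[
(1+1/\nu)\ell-\nu^{-1}\log|p_0(\theta)|-\log|p_1(\theta)|+o(1).
\]
By the same lemma, the error is dominated by $C(1+|\log|p_0||+|\log|p_1||)$. Both logarithms have mean zero. So the left side of \eqref{count} equals $2\pi(1+1/\nu)\ell+o(1)$.

Hence $\omega(\mathcal R)=0$, and \eqref{count} becomes \eqref{areaid}. Each $U_\lambda$ is open, so it is empty for $\lambda\notin\Gamma^\circ$. \qed

\section{Proof of Lemma \ref{slow}}

In this section $0<\eta<\pi/2$, and harmonic measures are taken in the comb of the vertical $\eta$. As the base point tends to $i\infty$, the ratio of two harmonic measures tends to the ratio of the lengths of the corresponding sets of $\theta$. For periodic sets, lengths are taken per period. In this way \eqref{areaid} controls the shape of the combs.

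\subsection{Upper bound for the heights}
We claim that
\begin{equation}\label{upper}
\varphi_\lambda(\pi q_k)\le C/q_k\qquad(\lambda\in\Gamma^\circ).
\end{equation}
Put $\ell=\varphi_\lambda(\pi q_k)$. The labels $m+j\alpha\in\lambda+2\Gamma$ with $0\le j<2q_k$ have height at least $\ell$. By Section \ref{cf}, consecutive teeth among them are at most $4\pi/q_k$ apart.

Let $u$ and $v$ be the harmonic measures of the parts of the boundary at heights in $[0,\ell/2)$ and in $[\ell/2,\ell)$. Comparison with a rectangle between two such teeth gives $u\le1-v\le Ce^{-q_k\ell/16}$ at height $3\ell/4$. If $q_k\ell$ is large, then $u\le v/2$ at that height, and also above it by the maximum principle. So on every vertical,
\[
|\{\theta\in[0,2\pi):L<\ell/2\}|\le\tfrac12\,|\{\theta\in[0,2\pi):\ell/2\le L<\ell\}| .
\]
Integrating against $\mathrm d\eta/(sc)$ contradicts \eqref{areaid}. This proves \eqref{upper}.

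Part (3) of the lemma follows. Given $y\le1$, let $k$ be minimal with $q_k>C/y$. By \eqref{upper}, labels with $H_\alpha(m+j\alpha)\ge y$ have $|j|<2q_k$. As $4q_k<q_{k+5}$, they are at least $1/(2q_{k+5})$ apart, and $q_{k+5}\le C_\varepsilon q_{k-1}^{1+\varepsilon}\le C_\varepsilon y^{-1-\varepsilon}$. For bounded type we can take $\varepsilon=0$, and \eqref{upper} gives $H_\alpha(m+j\alpha)\le C/|j|$.

\subsection{Lower bound for the heights}
Let $\ell=\max_\lambda\varphi_\lambda(\pi q_k)$ and $\sigma=1/q_{k+5}$. We claim that $\ell\ge c_1\sigma$. We may assume that $\ell/\sigma$ is small. Teeth higher than $\ell$ have $|j|\le2q_k$, so they are at least $\sigma$ apart.

Consider a tooth with height in $(\ell,4\ell)$, and let $u$ be its harmonic measure. Let $v$ be the harmonic measure of the rest of the boundary within distance $\sigma/2$ of its foot. These boundary sets lie at height at most $\ell$, and they are disjoint for different teeth.

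On the semicircle of radius $\sigma/4$ about the foot, comparison with the half-plane gives $u\le C\ell/\sigma$, and comparison with the half-disc of radius $\sigma/2$ gives $u+v\ge1/C$. Thus $u\le C(\ell/\sigma)v$ on the semicircle, and also outside it by the maximum principle.

We sum over the teeth and integrate in $\eta$. By \eqref{areaid}, the gaps with heights in $(\ell,4\ell)$ occupy an area at most $C(\ell/\sigma)\ell$ in $\mathcal F$. By \eqref{drop}, this area is at least $\ell/C$. The claim follows. Using the class which attains the maximum, we conclude:
\begin{equation}\label{dense}
\text{every real point is within $4\pi/q_k$ of a tooth of height at least $c_1/q_{k+5}$.}
\end{equation}

\subsection{Gaps are much shorter than they are high}
We now improve Lemma \ref{single}(3) to
\begin{equation}\label{thin}
g\le Ch^{1+2\gamma}\qquad\text{for small }h .
\end{equation}
Put the foot of the tooth at the origin of the comb variable $\xi$. Let $u$ be the harmonic measure of the tooth, extended by zero to the other teeth. It is subharmonic in $\{\Im\xi>0,\ |\xi|>h\}$. Set
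\[
P(\xi)=\frac{\Im\xi}{|\xi|^2},\qquad M(r)=\sup_{|\xi|\ge r}\frac{u(\xi)}{P(\xi)} .
\]
Then $M$ is nonincreasing, and $M(2h)\le Ch$ by comparison with the half-plane.

Since $\sum_{k\le k_0}\log(q_{k+5}/q_k)\le5\log q_{k_0+5}=O(k_0)$, there is $C_1$ such that, for every $k_0$, at least half of the indices $k\le k_0$ satisfy $q_{k+5}\le C_1q_k$. For such $k$ we call $r=1/q_k$ a \emph{good scale}. By \eqref{dense}, at a good scale some tooth contains a segment
\[
Y=\{\xi_0+iy:\ c_2r\le y\le2c_2r\},\qquad \xi_0\in[-4\pi r,4\pi r].
\]
Fix a constant $K$ with $Y\subset\{2r/K<|\xi|<Kr/2\}$. We claim that, for some $c_3>0$,
\begin{equation}\label{gain}
M(Kr)\le(1-c_3)M(r/K)\qquad\text{if $r$ is good and $r/K\ge2h$.}
\end{equation}

Indeed, $v=M(r/K)P-u$ is nonnegative and superharmonic in $\Omega=\{\Im\xi>0,\ |\xi|>r/K\}$. On $Y$ we have $u=0$, so $v\ge M(r/K)/(Cr)$ there. Hence $v\ge M(r/K)\,u_Y/(Cr)$, where $u_Y$ is the harmonic measure of $Y$ in $\Omega\setminus Y$. The segments $Y/r$ form a compact family. So Hopf's lemma gives $u_Y\ge rP/C$ on $|\xi|=Kr$, and the maximum principle extends this to $|\xi|\ge Kr$. This proves \eqref{gain}.

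Since $2^{(k-1)/2}\le q_k\le e^{Ck}$, there are at least $C^{-1}\log(1/h)-C$ good scales for which the intervals $[r/K,Kr]$ are disjoint and lie in $[2h,c_0]$. So $M(c_0)\le Ch^{1+2\gamma}$ for some $\gamma>0$. By Lemma \ref{single}(2), $\arctan g=\pi u(W(z_0))\le\pi M(c_0)/c_0$. This is \eqref{thin}.

By $G$-invariance, \eqref{thin} holds for all $\eta\notin\frac\pi2\Z$. Inserting it in \eqref{drop} gives part (1) of the lemma. A compact subinterval of a gap on the vertical $\eta=0$ stays in $U_\lambda$ for small $\eta$, in the chart $(\eta,\mu)$. So letting $\eta\to0$ in \eqref{thin} gives part (2). \qed

\section{Proof of Lemmas \ref{straight} and \ref{ren}}\label{secren}

\subsection{Shifts of the labels}
We first show that, on bounded sets,
\begin{equation}\label{shift}
H_\alpha(\pm\lambda+\lambda_0)\simeq H_\alpha(\lambda)\qquad(\lambda_0\in\nu\Gamma).
\end{equation}
By Lemma \ref{slow}(1), $h_\lambda(\eta)\simeq H_\alpha(\lambda)$ for every fixed $\eta$. Together with the action of $G$, this gives \eqref{shift} for $\lambda_0\in2\Gamma$.

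Now let $\nu=1$. The identity $A_{\eta,\theta+\pi}(x)=-A_{\eta,\theta}(x+\frac12)$ gives the case $\lambda_0=1$. The coefficient of $\zeta$ in $\check A_{\eta,\theta}$ is $e^{i\pi\alpha}\left[\begin{smallmatrix}0&0\\e^{i\theta}/s&1\end{smallmatrix}\right]$. So a translate in $x$ of $\check A_{\pi/4,\theta}$ belongs to $\cA$ and has $n=2$. By Lemma \ref{normal}(2), it is conjugate to $A_{\pi/4,\theta'}$ with $\theta'$ continuous in $\theta$. By (F1), $h_\lambda(\pi/4)=h_{\pm(\lambda-\alpha)+2m}(\pi/4)$ for a fixed sign and a fixed integer $m$. This gives the case $\lambda_0=\alpha$, and \eqref{shift} follows.

\subsection{Proof of Lemma \ref{straight}}
Let $I_1$ be a small open interval with endpoint $E_0$, on either side of it. We may assume that $\rho$ is nonconstant on $I_1$, however small $I_1$ is, since otherwise only one label is involved. We will find a continuous curve $p:I_1\to S\cap\{0\le\eta\le\pi/2\}$ with
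\begin{equation}\label{curve}
L(p(E))=L(E),\qquad \rho(p(E))=\pm\rho(E)+\pi\lambda_1,
\end{equation}
for a fixed sign and a constant $\lambda_1$.

\smallskip\noindent\textbf{Step 1: normalizing the frame.}
Fix a small $\delta$. For $\nu=2$, the function $\log(\zeta d)=2\log(1+\zeta)$ is a coboundary near $\Im x=\delta$. So for both values of $\nu$ we may replace $\zeta^{2-\nu}$ by $\zeta d$ in Definition \ref{critical}.

Taking determinants gives $\kappa_1\kappa_2\det F(x+\alpha)=\det F(x)$, so $\det F$ is a monomial in $\zeta$. Dividing the first column by it, we get $\det F=1$ and $\kappa_1\kappa_2=1$. For $\nu=2$ this gives $\kappa_1=\kappa_2=1$. For $\nu=1$ we achieve the same by a real translation of $x$ which is analytic in $E$. Thus
\begin{equation}\label{frame}
A_E(x)F(x)=F(x+\alpha)\diag(\zeta^{-1},\zeta d),\qquad\det F=1 .
\end{equation}

\smallskip\noindent\textbf{Step 2: gluing.}
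We define a rank two holomorphic bundle $\mathcal E_E$ on the $\zeta$-sphere. It is trivial near the annulus $|\Im x|\le\delta$. We attach the disc around $0$ by the frame $F$, and the disc around $\infty$ by the frame $\overline{F(\bar x,\bar E)}$. The bundle has trivial determinant, and it has a real structure when $E$ is real.

By \eqref{frame}, $A_E$ extends to a meromorphic map of $\mathcal E_E$ over the rotation $\zeta\mapsto e^{2\pi i\alpha}\zeta$. Its only poles are simple ones at $0$ and $\infty$, where the leading coefficient is $\diag(1,0)$.

By the Birkhoff--Grothendieck theorem, $\mathcal E_E\cong\mathcal O(k)\oplus\mathcal O(-k)$ with $k\ge0$. By Grauert's semicontinuity and direct image theorems \cite[Chapter 10]{GR}, $k$ is constant in a punctured disc about $E_0$. By the same theorems, the spaces of sections used below have bases on the punctured disc which extend holomorphically to $E_0$.

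\smallskip\noindent\textbf{Step 3: the case $k=0$.}
In a basis of global sections, $A_E$ becomes a Laurent polynomial of degree one, with determinant $d$ and with leading coefficients of trace one. Its invariants $t(E)$ and $n(E)$ are meromorphic at $E_0$. For $E\in I_1$, the basis can be chosen real and continuous in $E$, so $A_E$ is conjugate to a continuous family in $\cA$. After shrinking $I_1$, each of $n-1$ and $t-3$ either vanishes identically or has a fixed sign.

If $n>1$, Lemma \ref{normal}(2) gives the curve \eqref{curve}. If $n=1$, and $t<3$ in case $\nu=2$, then Lemma \ref{normal}(3), \eqref{KJ} and Lemma \ref{ends}(3) give a curve in the vertical $\eta=0$.

By Lemma \ref{normal}(4), the remaining cases occur only for $\nu=2$. In them, Lemmas \ref{normal}(3) and \ref{island} show that the labels of the gaps in $I_1$, if there are any, lie in one coset of $\Z$. This contradicts the hypothesis, since $\Gamma^\circ$ is dense.

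\smallskip\noindent\textbf{Step 4: the case $k\ge1$.}
Take the section of $\mathcal O(k)$ which vanishes to order $k$ at $\infty$, and multiply it by $e^{\pi ikx}$. The result $f$ has no zeros and satisfies $f(x+1)=(-1)^kf(x)$. It is of order $|\zeta|^{k/2}$ at $0$ and $|\zeta|^{-k/2}$ at $\infty$. It is unique up to a scalar, so it can be taken real for $E\in I_1$. The function
\[
r=\det\big(f(x+\alpha),A_E(x)f(x)\big)
\]
is $O(|\zeta|^{k-1})$ at $0$ and $O(|\zeta|^{1-k})$ at $\infty$. So it is constant in $x$, and it vanishes unless $k=1$. After shrinking $I_1$, it vanishes everywhere or nowhere on $I_1$.

If $r=0$, then $A_E$ is triangular. Its diagonal entries are real trigonometric polynomials of degree at most one with product $d$, and one of them has a leading coefficient of modulus one. This forces $\nu=2$ and the entries $\pm d$, $\pm1$. Then $L=0$ on $I_1$, contrary to the hypothesis.

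If $r\ne0$, then in the basis $(A_E(x-\alpha)f(x-\alpha),-f(x))$ the cocycle is
\[
\begin{pmatrix}q&-1\\d&0\end{pmatrix},\qquad
q(x)=r^{-1}\det\big(f(x+\alpha),A_E(x)A_E(x-\alpha)f(x-\alpha)\big).
\]
Near $\zeta=0$, write $f=e^{\pi ix}((f_1,f_2)+O(\zeta))$ in the frame $F$. By \eqref{frame}, $r=-e^{i\pi\alpha}f_1f_2$ and $rq=-e^{2\pi i\alpha}f_1f_2\,\zeta^{-1}+O(1)$. Hence $q=t(E)+2\cos(2\pi x-\pi\alpha)$, and the cocycle is $J'_{t(E)}$. Lemma \ref{ends}(3) gives a curve \eqref{curve} in the vertical $\eta=\pi/2$.

\smallskip\noindent\textbf{Step 5: comparing heights.}
Let $\lambda$ be an interior point of $\rho(I_1)/\pi$, and put $\lambda'=\pm\lambda+\lambda_1$. We discard the finitely many $\lambda$ for which $\lambda'\in\Z\cup(\alpha+\Z)$.

If $\lambda'\notin\Gamma^\circ$, then $h(\lambda)=0=H_\alpha(\lambda')$ by Lemma \ref{area}. If $\lambda'\in\Gamma^\circ$, the ridge of $U_{\lambda'}$ separates $\{\rho<\pi\lambda'\}$ from $\{\rho>\pi\lambda'\}$ in $S\cap\{0\le\eta\le\pi/2\}$. So the curve $p$ meets the ridge, and
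\[
\min_{0\le\eta\le\pi/2}h_{\lambda'}(\eta)\le h(\lambda)\le\max_{0\le\eta\le\pi/2}h_{\lambda'}(\eta).
\]
By Lemma \ref{slow}(1), $h(\lambda)\simeq H_\alpha(\pm\lambda+\lambda_1)$. The hypotheses on the labels now give $\lambda_1\in\Gamma$. For $\nu=2$ they also show that $\lambda\mapsto\pm\lambda+\lambda_1$ preserves the class $2\Gamma$. So $\lambda_1\in\nu\Gamma$, and \eqref{shift} completes the proof. \qed

\subsection{Proof of Lemma \ref{ren}}
By \eqref{shift} we may assume that $\lambda_0=0$ and $\kappa>0$. The cocycles $J_t$ and $K_E$ are even and periodic in $x$, so $H_{-\alpha}=H_{\alpha+1}=H_\alpha$. Thus $H_\alpha$ depends only on the group $\Gamma_\alpha$.

The numbers $1$ and $1/\kappa$ are positive primitive elements of $\Gamma_\alpha$. Since the Farey graph is connected, they are joined by a finite chain of positive elements in which any two neighbours form a basis. So it is enough to treat
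\[
0<\alpha<1,\qquad\alpha'=-1/\alpha,\qquad\kappa=1/\alpha .
\]

Write $A_\theta=A_{\pi/4,\theta}$, and fix $\theta_0$ with $L(\theta_0)=0$. Let $\delta>0$. By Lemma \ref{normal}(1), $\zeta A_\theta$ is dominated over the disc $|\zeta|\le e^{-2\pi\delta}$ for $\theta$ near $\theta_0$. In a holomorphic frame adapted to the splitting, $A_\theta$ is diagonal. Its entries are $\zeta^{-1}$ and $\zeta^{2-\nu}$, multiplied by nonvanishing functions which equal $1$ at $\zeta=0$. The logarithms of these functions are coboundaries. So $A_\theta$ is critical at $\theta_0$, with $\kappa_1=\kappa_2=1$ and a frame $F=(F_1,F_2)$.

Choose an interval $I_*=[x_*,x_*+\alpha]$ on which $d>0$. Gluing its ends by $A_\theta$ gives an orientable plane bundle over a circle, depending analytically on $\theta$. This bundle is trivial, hence real analytically trivial \cite{Gr}. So near $I_*$ there is a real analytic matrix $B(x)=B(x,\theta)$ with positive determinant such that
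\[
B(x+\alpha)=A_\theta(x)B(x)
\]
for $x$ near $x_*$. We extend $B$ to the right by this relation, and put
\[
\hat A_\theta(x)=B(x)^{-1}B(x+1)\qquad(x\text{ near }I_*).
\]
Since $A_\theta$ is $1$-periodic, $\hat A_\theta$ extends to an $\alpha$-periodic real analytic function. We iterate it over $x\mapsto x-1$, which is the rotation by $\alpha'$ in the variable $x/\alpha$.

For $x\in I_*$ and $l\ge1$, choose $k\ge0$ with $x'=x-l+1+k\alpha\in I_*$. Then $k=l/\alpha+O(1)$, and
\[
\hat A_\theta(x-l+1)\cdots\hat A_\theta(x)=B(x')^{-1}A_\theta^{(k)}(x)B(x+1).
\]
Comparing norms, and comparing the variation of angles with $\theta$, we obtain
\begin{equation}\label{scale}
L(\hat A_\theta)=L(\theta)/\alpha,\qquad\rho(\hat A_\theta)=\rho(\theta)/\alpha+\mathrm{const}.
\end{equation}

We check that $\hat A_\theta$ is a critical family. Let $(w_1,w_2)=(-1,2-\nu)$ and
\[
\psi_j(x)=e^{\pi iw_jx(x-\alpha)/\alpha}F_j(x)\qquad(j=1,2).
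\]
Then $\psi_j(x+\alpha)=A_\theta(x)\psi_j(x)$. So $\hat F_j(x)=B(x+1)^{-1}\psi_j(x+1)$ is $\alpha$-periodic, and
\begin{equation}\label{newframe}
\hat A_\theta(x)\hat F_j(x)=e^{\pi iw_j(1-\alpha)/\alpha}\,e^{2\pi iw_jx/\alpha}\,\hat F_j(x-1).
\end{equation}
This is the relation of Definition \ref{critical} in the variable $x/\alpha$. For $\nu=2$ we have $w_2=0$, so again $\kappa_2=1$.

If $\nu=1$, then $\det\hat A_\theta>0$. If $\nu=2$, then $\det\hat A_\theta$ is positive apart from one double zero per period. This zero does not depend on $\theta$, and $\hat A_\theta$ has rank one there. So after a real translation, $\det\hat A_\theta=e^ud$ in the variable $x/\alpha$, with $u$ real analytic. Taking determinants in \eqref{newframe} shows that $u$ has mean zero. It is therefore a coboundary, and we remove it by multiplying $B$ by a scalar function.

The winding number of $a_+$ for $\hat A_\theta$ is constant in $\theta$. It vanishes when $\theta$ lies in a gap, since $\hat A_\theta$ is then dominated, and gaps accumulate at $\theta_0$ by Lemma \ref{area}. Thus $\hat A_\theta$ is a family of cocycles over $\alpha'$, critical at $\theta_0$.

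By Lemma \ref{area}, the gap labels of the pair $(L/\alpha,\rho/\alpha)$ are exactly $\Gamma_\alpha^\circ/\alpha=\Gamma_{\alpha'}^\circ$. In view of \eqref{scale}, Lemma \ref{straight} gives $h_\lambda(\pi/4)/\alpha\simeq H_{\alpha'}(\lambda/\alpha)$ for the labels attained near $\theta_0$. By compactness, this holds on every bounded set of labels. Since $h_\lambda(\pi/4)\simeq H_\alpha(\lambda)$, the lemma is proved. \qed

\section{Spectral analysis}\label{spectral}

We will use the following case of Whitney's extension theorem. Let $f$ be a function on a perfect compact set $K\subset\R$ whose difference quotients extend to a positive continuous function on $K\times K$. Then $f$ extends to a $C^1$ diffeomorphism of $\R$. The extension can be taken in $C^{1+\gamma}$ if the quotients are $\gamma$-H\"older.

\subsection{Proof of Theorem \ref{T1}}
Let $e=\pm1$ be the sign of $\kappa$, and consider the two spectral pairs
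\[
\big(|\kappa|L_\alpha(eE),\ \pi\kappa N_\alpha(eE)+\pi\lambda_0\big)\qquad\text{and}\qquad\big(L_{\alpha'}(E),\ \pi N_{\alpha'}(E)\big).
\]
We have $\kappa\Gamma_\alpha^\circ+\lambda_0=\Gamma_{\alpha'}^\circ$. So by Lemma \ref{area} the two pairs have the same dense set of gap labels in $J'$. Matching labels, and matching left and right endpoints of gaps, defines an increasing homeomorphism of $e\Sigma_\alpha[J]$ onto $\Sigma_{\alpha'}[J']$.

By Lemmas \ref{ren} and \ref{slow}(3), Lemma \ref{rigid} applies at every point of $e\Sigma_\alpha[J]$. The local maps which it provides agree with this homeomorphism on the spectrum. So its difference quotients extend to a positive continuous function, which is H\"older continuous if $\alpha$ is of bounded type. Whitney's theorem completes the proof. \qed

\subsection{Proof of Theorem \ref{T2}}
Since $\alpha$ is quadratic, there is a unit $\beta>1$ with $\beta\Gamma=\Gamma$. Replacing it by a power, we may assume that $\beta-1\in\nu\Gamma$. We write $y^*$ for the Galois conjugate of $y\in\Q(\alpha)$, so that $|\beta^*|=1/\beta$.

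Let $\mathcal K\subset[0,1]\cap\frac12\Gamma$ be the set of values of $\tilde N_\alpha$ in the gaps. It contains $0$, $1$ and the points $l/\beta$ with $l\in\Z$, $0<l<\beta$. In terms of $N_\alpha$, each branch $y\mapsto\beta y-l$ of the map $y\mapsto\beta y\bmod1$ has the form $\lambda\mapsto\beta\lambda+\lambda_0$ with $\lambda_0\in\nu\Gamma$. So the branches preserve $\mathcal K$. With $M_0=\beta^2/(\beta-1)$, they satisfy
\begin{equation}\label{conj}
|(\beta y-l)^*|-M_0\le\beta^{-1}(|y^*|-M_0).
\end{equation}

Fix a large $M>M_0+1$. The set $\{y\in\mathcal K:|y^*|\le M\}$ is finite, since the pairs $(y,y^*)$ lie in a lattice. It is forward invariant by \eqref{conj}, and it contains $0$, $1$ and the points $l/\beta$. It therefore defines a Markov partition for $y\mapsto\beta y\bmod1$. On each of the corresponding clusters, we let $T$ be the $C^{1+\gamma}$ map given by Theorem \ref{T1} with $\alpha'=\alpha$ and $\kappa=\beta$. This is a Markov map, and it is mixing because the $\beta$-transformation is.

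It remains to prove expansion. Consider a gap inside a cylinder of depth $k$, with label $m+j\alpha$ and value $y\in\mathcal K$. The first $k-1$ iterates of $y$ are not endpoints of the partition. So \eqref{conj} gives $|y^*|\ge\beta^{k-1}$, and hence $|j|\ge\beta^k/C$. The spectrum has measure zero \cite{AK,BHJ}, so the diameter of the cylinder is the total length of its gaps. By Lemma \ref{slow}(2) and (3), this is at most
\[
C\sum_{|j|\ge\beta^k/C}|j|^{-1-\gamma}\le C\beta^{-\gamma k}.
\]
The difference quotients of $T$ are H\"older continuous, so these bounds give uniformly bounded distortion of the iterates on cylinders. Since $T^{k-1}$ maps a cylinder of depth $k$ onto one of finitely many clusters, we get $(T^{k-1})'\ge\beta^{\gamma k}/C$ on $\Sigma_\alpha$. Thus $\Sigma_\alpha$ is dynamically defined.

Part (1) holds for every such set \cite[Chapter 4]{PT}. A cylinder of depth $k$ has $\mathrm dN_\alpha$-measure comparable to $\beta^{-k}$, and the same is true for the measure of maximal entropy. So part (2) follows from \cite{PW}.

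For part (3), let $N_\alpha(E)\in\Q(\alpha)$. The orbit of $\tilde N_\alpha(E)$ has bounded denominators, and by \eqref{conj} it has bounded conjugates, so it is finite. Hence some iterate of $E$ is periodic, with a multiplier $\sigma>1$. An expanding $C^{1+\gamma}$ germ is $C^1$ conjugate to its linear part. So there are a closed set $Y=\sigma Y$ and a $C^1$ germ $\phi$, with $\phi(0)=E$ and $\phi'(0)>0$, which carries $Y$ onto $\Sigma_\alpha$ near $E$. Then $\sigma^k(\Sigma_\alpha-E)$ converges to $\phi'(0)Y\cup\{\infty\}$. \qed

\subsection{Proof of Theorem \ref{T3}}
Here $\nu=1$. By the Thouless formula, $(L,\pi N)$ is a spectral pair on $I$. Also $\pi N$ is the rotation number of $A_E$, and the gap labels lie in $\Gamma$.

Let $E_0\in\Sigma\cap I$, and let $\delta>0$ be small. By (F3), $A_{E_0}(\cdot+i\delta)$ is dominated, and so is $A_E(\cdot+i\delta)$ for $E$ near $E_0$. In a holomorphic frame adapted to the splitting, the diagonal entries have winding numbers $-1$ and $1$. After removing coboundaries they are $\kappa_1(E)\zeta^{-1}$ and $\kappa_2(E)\zeta$, with $|\kappa_1\kappa_2|=1$. Thus, for $\epsilon$ near $\delta$,
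\[
L(A_E(\cdot+i\epsilon))=2\pi\epsilon+\log|\kappa_1(E)| .
\]
If $E\in\Sigma$, the left side is convex in $\epsilon$ and equals $2\pi\epsilon$ for small $\epsilon>0$, so $|\kappa_1(E)|=1$. The spectrum has no isolated points, so by analyticity $|\kappa_1(E)|=1$ for all real $E$ near $E_0$. Hence the family is critical at $E_0$.

By Lemma \ref{straight}, the heights of \eqref{jacobi} satisfy $h\simeq H_\alpha$ near $E_0$. In particular, all but finitely many of the points of $\Gamma$ attained by $N$ near $E_0$ label open gaps. So $\Sigma\cap I$ is nowhere dense, and the collapsed gaps form a discrete subset of $I$.

If $E_0$ is not a collapsed gap, there is a point of $\Sigma_\alpha$ with the same density of states and of the same type in the sense of Lemma \ref{rigid}. That lemma, Lemma \ref{slow}(3) and Whitney's theorem give the diffeomorphism. \qed

\appendix

\section{Proof of Lemma \ref{rigid}}

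Put $\pi\lambda_*=\rho_1(x_1)$. We work in a neighbourhood of $x_1$ so small that all labels $\lambda\ne\lambda_*$ attained in it have small heights and satisfy $|h_2(\lambda)-h_1(\lambda)|\le Ch_1(\lambda)^{1+\gamma}$. Fix $\varepsilon\le\gamma/3$, with $\varepsilon=0$ if this is allowed in \eqref{sep}.

\subsection*{Step 1: a modulus of continuity}
Let $x\in\Sigma_1$ be near $x_1$. Let $m(r)$ be the mean of $L_1$ over the circle $|z-x|=r$, and put $n(r)=(\rho_1(x+r)-\rho_1(x-r))/\pi$. Jensen's formula gives $rm'(r)=n(r)$.

In the disc $|z-x|<r$, the function $L_1$ is a positive harmonic function minus a Green potential. On $|z-x|\le r/2$, the harmonic part lies between $m(r)/3$ and $3m(r)$. The potential has mean at most $Cn(r)$ over each of the intervals $(x-r/2,x)$ and $(x,x+r/2)$.

So either $n(r)\ge m(r)/(6C)$, or both intervals contain a point where $L_1\ge m(r)/6$. In the second case these points lie in different gaps, whose labels differ by at most $n(r)$, and \eqref{sep} applies. In both cases $rm'(r)\ge m(r)^{1+\varepsilon}/C$.

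Integrating, we find $m(r)\le C(\log1/r)^{-1/\varepsilon}$ if $\varepsilon>0$, and a power bound if $\varepsilon=0$. Therefore
\begin{equation}\label{modulus}
L_1(z)^{\gamma-\varepsilon}\le\Omega(|z-x|),
\end{equation}
where, for small $r$, $\Omega(r)=C(\log1/r)^{-2}$ in general, and $\Omega(r)=Cr^{\gamma'}$ with $\gamma'>0$ if $\varepsilon=0$.

\subsection*{Step 2: a quasiconformal map}
For the labels $\lambda\ne\lambda_*$ with $h_1(\lambda)>0$, put $r_\lambda=c_1h_1(\lambda)^{1+\varepsilon}$. By \eqref{sep}, if $c_1$ is small, the squares of half-side $r_\lambda$ centred at the tips of the teeth are disjoint, and each meets only one tooth. With $\chi(u)=\max(1-|u|,0)$, define
\[
\Phi(\xi+iy)=\xi+iy+i\sum_\lambda\big(h_2(\lambda)-h_1(\lambda)\big)\,\chi\Big(\frac{\xi-\pi\lambda}{r_\lambda}\Big)\,\chi\Big(\frac{y-h_1(\lambda)}{r_\lambda}\Big).
\]
Then $\|D\Phi-I\|\le Cy^{\gamma-\varepsilon}$, and this norm is uniformly small. So $\Phi$ is quasiconformal. It preserves vertical lines, changes heights by less than a factor $2$, and maps each of these teeth onto the corresponding tooth of the second comb.

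For small $y_0$, let $V_1$ and $V_2$ be the domains \eqref{box} at $x_1$ and $x_2$, with heights $y_0$ and $2y_0$. Let $J\ni x_1$ be the base of $V_1$. By the assumption on the types of the $x_i$, the tooth $\lambda_*$ is either absent from both combs or forms the same side of both rectangles. So $\Phi(W_1(V_1))\subset W_2(V_2)$, and
\[
f=W_2^{-1}\circ\Phi\circ W_1
\]
is a quasiconformal embedding of $V_1$. Its imaginary part tends to zero on $J$.

Extend its Beltrami coefficient $\mu$ by reflection, and by zero elsewhere. By \eqref{modulus}, $|\mu(z)|\le C\Omega(|z-x|)$ for every $x\in\Sigma_1\cap J$. For $0\le u\le1$, let $f_u=z+O(1/z)$ be the quasiconformal map of $\C$ with Beltrami coefficient $u\mu$. It preserves $\R$.

The map $f\circ f_1^{-1}$ is conformal on $f_1(V_1)$ and has real boundary values on $f_1(J)$. By reflection, it extends to an analytic diffeomorphism of $f_1(J)$ onto an interval. So $f$ extends to an increasing homeomorphism on $J$. The identity $W_2\circ f=\Phi\circ W_1$ persists on $J$, and gives $\rho_2\circ f=\rho_1$ and $f(x_1)=x_2$. It remains to study the difference quotients of $f_1$.

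\subsection*{Step 3: difference quotients}
By the variational formula for the Beltrami equation \cite[Chapter V]{Ah},
\[
\partial_uf_u(a)=-\frac1\pi\iint\frac{\sigma_u(z)}{z-f_u(a)}\dd^2z,\qquad |\sigma_u\circ f_u|=\frac{|\mu|}{1-u^2|\mu|^2}.
\]
Hence, for $a\ne b$,
\begin{equation}\label{quot}
\log\frac{f_1(a)-f_1(b)}{a-b}=-\frac1\pi\int_0^1\!\!\iint\frac{\sigma_u(z)}{(z-f_u(a))(z-f_u(b))}\dd^2z\dd u .
\end{equation}

The maps $f_u$ and $f_u^{-1}$ are uniformly H\"older on compact sets. So $|\sigma_u(z)|\le\Omega_1(|z-f_u(x)|)$ for $x\in\Sigma_1\cap J$, with $\Omega_1$ of the same form as $\Omega$. For $a,b\in\Sigma_1\cap J$, the integrand in \eqref{quot} is thus compactly supported and bounded by
\[
\frac{\Omega_1(|z-f_u(a)|)}{|z-f_u(a)|^2}+\frac{\Omega_1(|z-f_u(b)|)}{|z-f_u(b)|^2}.
\]
Since $\int_0\Omega_1(r)\dd r/r<\infty$, the integrands are uniformly integrable. So the right side of \eqref{quot} is continuous in $(a,b)$, including on the diagonal.

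Suppose finally that $\Omega_1(r)=Cr^{\gamma''}$, and that $f_u(a)$ and $f_u(b)$ are moved by at most $\delta$. The discs of radius $\delta^{1/4}$ around them contribute $O(\delta^{\gamma''/4})$ to the inner integral. Outside these discs, the integrand changes by $O(\delta^{1/4})$. So \eqref{quot} is H\"older continuous. \qed

\end{document}
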